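\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\opt}{OPT}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\vec{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Nearly Optimal Parallel Solver for Implicit Positive Linear Programs via Lazily-Centered Random Pricing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study packing linear programs with $m$ constraints whose columns can be reached only through a pricing oracle, together with their covering duals. This is the setting of the Lagrangian relaxation algorithms of Plotkin--Shmoys--Tardos and Garg--K\"onemann. We give a randomized $\eps$-approximate solver that makes $\tO(m)$ oracle calls, groups them into $\tO(\sqrt m/\eps^C)$ parallel rounds, and does $\tO(m^2+m/\eps^C)$ further work, where $C$ is a large absolute constant. No bound depends on the width or on the number of columns. For $\eps\ge m^{-1/C}$, accuracy therefore costs only logarithmic factors in total work. Earlier general solvers call the oracle sequentially, and they use either $\tO(m/\eps^2)$ calls and $\tO(m^2/\eps^2)$ work, or $\tO(m^3)$ work. We also prove that $\tilde\Omega(\sqrt m)$ rounds are necessary. Our technique, \emph{lazily-centered random pricing}, simulates a center-of-gravity method while computing only $\poly(\log m/\eps)$ of its centers, each to low accuracy.
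\end{abstract}

\section{Introduction}

Let $A\in\R^{m\times n}_{\ge0}$ have no zero column. The packing LP of $A$ and its covering dual are
\begin{equation}\label{eq:lp}
\max_{x\ge0}\{\one^Tx: Ax\le\one\}\qquad\text{and}\qquad\min_{y\ge0}\{\one^Ty:A^Ty\ge\one\}.
\end{equation}
Write $\opt$ for their common value. A feasible $x$ of value at least $(1-\eps)\opt$ is a \emph{$(1-\eps)$-approximation}, and a feasible $y$ of cost at most $(1+\eps)\opt$ is a \emph{$(1+\eps)$-approximation}.

In many applications the rows are $m$ resources, while the columns are paths, trees, cuts or schedules and are too numerous to list. Such an \emph{implicit} LP is given by a \emph{pricing oracle}. On input $y\in\R^m_{\ge0}$, the oracle returns a column $a$ that minimizes $\ip{a,y}$. We allow it to miss the minimum by a factor $1+\eps/m$, provided that its answer depends only on $y$. A \emph{round} is a set of calls made simultaneously. Work outside the oracle is counted in operations on real numbers, including $\exp$, $\log$ and drawing a uniform random number. Throughout,
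\[
\eps\in(0,1/20],\qquad L=\lceil10\log(m/\eps)\rceil,
\]
and $\tO$ hides powers of $L$.

This paper addresses two questions about implicit LPs. How must the running time depend on $\eps$? How far can the computation be parallelized?

\subsection{Overview of Prior Methods}

For explicit matrices with $\mathrm{nnz}(A)$ nonzeros, both questions are well understood. Luby and Nisan~\cite{LN93} gave a width-independent solver with $\tO(\eps^{-4})$ parallel iterations. Allen-Zhu and Orecchia~\cite{AO15} reached $\tO(\eps^{-3})$, and Wang, Mahoney, Mohan and Rao~\cite{WMMR15} reached $\tO(\eps^{-2})$; see also~\cite{MRWZ16}. Diakonikolas and Kornowski~\cite{DK26} recently obtained $\tO(1/\eps)$ and showed that this is nearly optimal for deterministic algorithms based on matrix-vector products. Sequentially, Koufogiannakis and Young~\cite{KY14} moved $\eps$ out of the leading term, with time $\tO(\mathrm{nnz}(A)+(m+n)/\eps^2)$. All of these algorithms read every column.

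General solvers for implicit LPs are of two kinds; see Table~\ref{tab:times}. The first is Lagrangian relaxation~\cite{GK94,PST95}, whose standard width-independent form is due to Garg and K\"onemann~\cite{GK07}. Its iterations are cheap, but there are $O(m\log m/\eps^2)$ of them. Klein and Young~\cite{KY15} proved that a factor $\eps^{-2}$ in the number of calls is unavoidable in a parameter range where that number is well below $m$. Bienstock and Iyengar~\cite{BI06} obtained a rate of $1/\eps$, at the price of a polynomial factor in the dimension and of quadratic subproblems. The second kind is the cutting plane method~\cite{Vai96,JLSW20}. It needs only $\tO(m)$ calls, but it spends $\tO(m^2)$ work on each.

Both kinds are sequential. Koh, Weinstein and Yingchareonthawornchai~\cite{KWY25} point out that the parallel solvers above do not readily extend to implicit LPs, and they overcome this for cut LPs by using the structure of near-minimum cuts. Sublinear depth is also known for Lipschitz convex minimization~\cite{DBW12,BJLLS19,CGJS23}, but those bounds concern additive error over a norm ball.

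\begin{table}[h]
\centering
\begin{tabular}{l|c|c|c|}
 & Oracle calls & Rounds & Further work\\
\hline\hline
Garg and K\"onemann~\cite{GK07} & $\tO(m/\eps^2)$ & $\tO(m/\eps^2)$ & $\tO(m^2/\eps^2)$\\
Cutting planes~\cite{JLSW20} & $\tO(m)$ & $\tO(m)$ & $\tO(m^3)$\\
Theorem~\ref{thm:main} & $\tO(m)$ & $\tO(\sqrt m/\eps^C)$ & $\tO(m^2+m/\eps^C)$
\end{tabular}
\caption{General solvers for implicit LPs. Columns may be dense.}
\label{tab:times}
\end{table}

\subsection{Our Main Results}

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm with the following guarantees. Given a pricing oracle, with probability at least $1-\eps/m$ it returns a $(1-O(\eps))$-approximation to the packing LP and a $(1+O(\eps))$-approximation to the covering LP. It makes $O(mL^2)$ oracle calls in $\tO(\sqrt m/\eps^C)$ rounds. Outside the oracle it has work $\tO(m^2+m/\eps^C)$ and depth $\tO(\sqrt m/\eps^C)$.
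\end{theorem}

If a call takes time $\mathcal T$ and $\eps\ge m^{-1/C}$, the total time is $\tO(m(\mathcal T+m))$. Up to logarithmic factors, this is what Garg--K\"onemann spends on a constant-factor approximation. To our knowledge, Theorem~\ref{thm:main} is the first general bound in which the quadratic term has no polynomial dependence on $1/\eps$. We also know of no earlier general solver with $o(m)$ rounds.

The number of calls is nearly optimal: for $A=I$, a good packing uses $\Omega(m)$ distinct columns, and each must be obtained from the oracle. Writing down that many price vectors already takes $\Omega(m^2)$ work. The exponent of $m$ in the number of rounds is optimal as well.

\begin{theorem}\label{thm:lower}
Suppose that a randomized algorithm makes at most $Q$ calls to an exact pricing oracle in $r$ rounds, and that on every instance it returns, with probability at least $1/2$, a feasible covering solution of cost at most $\alpha\opt$. Then
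\[
r\ge\sqrt{\frac{m}{2\alpha\lceil\log_2(10Q+10)\rceil}}-2 .
\]
\end{theorem}

The upper bound has three limitations. Our analysis gives a value of $C$ in the hundreds, so the result is asymptotic. The oracle must be almost exact, whereas Garg--K\"onemann tolerates any approximation factor. Finally, particular LPs with sparse columns or other structure can be solved faster by specialized methods, as in~\cite{CQ17}.

\subsection{Our Main Techniques}

A center-of-gravity method keeps a log-concave distribution over candidate price vectors. Whenever its mean violates a column, the method gains a constant in a log-volume potential whose range is $\tO(m)$. This is why it needs few calls. It is slow because every new column requires a new center.

We recompute the center only after a batch of $m/\poly(L/\eps)$ columns. In between, the true center moves, and a column that cuts off the stale center need not cut off the true one. However, the true center moves noticeably on only a small set of coordinates. We cannot afford to find this set, so we make the oracle miss it. We perturb the prices at random and apply a Garg--K\"onemann update after every round. If the oracle's random answer is concentrated on few coordinates, the update raises the expected minimum column price by a definite amount. That price is bounded, so concentrated rounds are rare. The same argument makes the algorithm insensitive to errors in the centers, which can then be computed by sampling.

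Several ingredients are borrowed. Cutting through the mean of a sampled distribution follows Bertsimas and Vempala~\cite{BV04}, and the Legendre transform of a log-partition function appears in the entropic barrier~\cite{BE15}. Random perturbation of linear objectives follows~\cite{KV05,DBW12}, and working with a stale copy of the iterate is common in interior point methods~\cite{CLS19}. The goal of keeping simultaneous updates from interfering comes from~\cite{WMMR15}. We sample the matrix as in~\cite{GK95,KY14}, couple Langevin dynamics as in~\cite{Dal17}, and prove the lower bound with a hidden chain in the style of Nemirovski~\cite{Nem94}.

\section{Faster Parallel Solver for Implicit Packing LPs and Covering LPs}

We first solve a decision problem: find a covering solution of cost about $m$, or a packing solution of value about $m$. Until the end of Section~\ref{sec:routines} we assume $m\ge(L/\eps)^{C_0}$ for a sufficiently large constant $C_0$. Smaller $m$ is treated in Appendix~\ref{app}. Maxima, minima, absolute values, powers and scalar functions act on vectors coordinatewise, and $\circ$ is the coordinatewise product.

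\subsection{Algorithm and Main Theorem for the Covering LP Solver}

\paragraph{The center of a list.}
Let $S$ be a list of columns, and let $A_S$ be the $m\times|S|$ matrix they form. Let $\phi$ be the even function with $\phi(0)=0$ and $\phi''(s)=(1+|s|)^{-1-1/L}$, and let
\[
\ell(r)=\Bigl(1+\bigl((1-r)_+/\eps\bigr)^3\Bigr)^{1/3}-1 .
\]
Both functions are convex and $C^2$, with bounded second derivatives. They satisfy $|\phi'|\le L$, $\ -1/\eps\le\ell'\le0$ and $0\le\ell(r)\le(1-r)_+/\eps$. For $y,c,z\in\R^m$ define
\begin{gather*}
U_S(y)=\sum_i\phi(y_i)+\sum_{a\in S}\ell(\ip{a,y}),\qquad
\Lambda_S(c)=\log\int_{\R^m}e^{\ip{c,y}-U_S(y)}\,dy,\\
H_S(z)=\sup_c\{\ip{c,z}-\Lambda_S(c)\}.
\end{gather*}
Put $\bar m=(1+\eps)m$, $\ \mathcal Z=\{z\ge0:\one^Tz=\bar m\}$ and $R(z)=\sum_iz_i\log z_i$. The \emph{potential} of $S$ is
\[
\Psi(S)=\min_{z\in\mathcal Z}\{H_S(z)+R(z)\},
\]
and the minimizer $z_S$ is the \emph{center} of $S$. We also write $\Gamma_S(y)=\sum_{a\in S}(1-\ip{a,y})_+$ for the total violation of $y$.

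\paragraph{Parameters.}
Set $\sigma=\eps/L$, $\ \beta=40L^4/\eps^2$ and $\kappa=\eps^2/(110L^2)$. The calls are grouped into \emph{epochs} of $N$ calls, \emph{batches} of $b$ calls and rounds of $q$ calls. Here $N,b,q$ are the largest powers of two with
\begin{equation}\label{eq:params}
N\le\frac{\eps m}{2\beta},\qquad b\le\frac{10^{-6}\eps^3\kappa N}{\beta^2L^2},\qquad q\le\frac{\sqrt{\kappa N}}{20\beta}.
\end{equation}
Our assumption on $m$ gives $L\le q\le b\le N\le m$. Finally set
\[
E=\lceil200mL/N\rceil,\qquad \Xi=EL^2/\eps,\qquad\delta=b^2/(10Nm).
\]
Each of $m/b$, $\sqrt m/q$, $E$, $\Xi$ and $1/\delta$ is at most $\poly(L/\eps)$. The routine $\textsc{Center}(S)$, described in Section~\ref{sec:state-routines}, returns $\hat z\in\mathcal Z$ with $\E\|\hat z-z_S\|_1\le\delta m$.

\begin{algorithm}[h]
\caption{Lazily-centered random pricing}\label{alg:main}
\begin{algorithmic}[1]
\State $S\gets$ empty list
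\For{each of $E$ epochs}
\State $y\gets2\eps\one$
\For{each of $N/b$ batches}
\State $\hat z\gets\textsc{Center}(S)$, \quad $y\gets\max\{y,\ (1+5\eps)\hat z+2\eps\one\}$
\For{each of $b/q$ rounds}
\State \textbf{if} $\one^Ty>(1+12\eps)m$ \textbf{then} end the epoch\label{line:budget}
\State Draw $\xi_1,\dots,\xi_q\in\R^m$ with i.i.d.\ entries of density $\frac1{2\sigma}e^{-|s|/\sigma}$
\State \textbf{if} $\|\xi_j\|_\infty>\eps$ for some $j$ \textbf{then} halt and fail\label{line:fail}
\State In parallel, let $a_j$ be the oracle's answer to $v_j=y+\xi_j$
\State \textbf{if} $\ip{a_j,v_j}\ge1$ for some $j$ \textbf{then return} $(1+\eps/m)v_j$
\State $\lambda\gets\sum_{j}\min\{\beta a_j,\one\}$
\State \textbf{if} $\|\lambda\|_\infty\le L$ \textbf{then} append $a_1,\dots,a_q$ to $S$ \Comment{the round is \emph{kept}}
\State $y\gets y+y\circ\lambda$\label{line:update}
\EndFor
\EndFor
\EndFor
\State \Return $S$
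\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:cover}
Algorithm~\ref{alg:main} makes at most $201mL$ oracle calls, and every row of $A_S$ has sum at most $\Xi$ at all times. With probability at least $1-(\eps/m)^5$ it returns either
\begin{enumerate}
\item a feasible covering solution of cost at most $(1+15\eps)m$, or
\item a list $S$ such that $\Gamma_S(y)\ge\eps m$ for every $y\ge0$ with $\one^Ty=m$.
\end{enumerate}
\end{theorem}

\subsection{Algorithms and Main Theorems for Centering and for the Packing LP Solver}\label{sec:state-routines}

The matrix $A_S$ may have more than $m^2$ nonzeros, so we cannot read it once per batch. We maintain the prefix sums of its rows, at a cost of $O(m)$ per appended column, and access it through the following lemma. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:sample}
Suppose that the row sums of $A_S$ are at most $\Xi$ and $|S|=\tO(m)$. For any integer $s\ge1$, we can do each of the following in $\tO(sm)$ work and $\poly(L,\log s)$ depth.
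\begin{enumerate}
\item Given $v\in\R^m$, compute $\hat r$ with $\E\|\hat r-A_S^Tv\|_1\le\Xi\|v\|_1/\sqrt s$.
\item Given $w\in[0,1]^{|S|}$, compute $\hat p\in[0,\Xi]^m$ with $\E\hat p=A_Sw$ and $\E\|\hat p-A_Sw\|_\infty\le\Xi\sqrt{L/s}$.
\end{enumerate}
\end{lemma}

Algorithm~\ref{alg:center} moves $M$ particles. Their mean takes mirror descent steps, and their deviations from the mean take Langevin steps. A bar on a particle quantity denotes its average over $j=1,\dots,M$.

\begin{algorithm}[h]
\caption{$\textsc{Center}(S)$, with parameters $K,M,h,s$}\label{alg:center}
\begin{algorithmic}[1]
\State $z\gets(1+\eps)\one$, \quad $X_1,\dots,X_M\gets0$
\For{each of $K$ steps}
\For{$j=1,\dots,M$ in parallel}
\State $Y_j\gets z+X_j$; \ draw a standard Gaussian $\zeta_j\in\R^m$
\State $\hat r_j\gets$ estimate of $A_S^TY_j$; \quad $\hat p_j\gets$ estimate of $A_S(-\eps\ell'(\hat r_j))$
\State $d_j\gets\phi'(Y_j)-\hat p_j/\eps$
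\EndFor
\State $X_j\gets X_j-h(d_j-\bar d)+\sqrt{2h}\,(\zeta_j-\bar\zeta)$ for all $j$
\State $z\gets$ the multiple of $(z\circ e^{-h\bar d})^{1/(1+h)}$ that lies in $\mathcal Z$
\EndFor
\State \Return the average of the $K$ updated values of $z$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:center}
Under the hypotheses of Lemma~\ref{lem:sample}, there are $K,M,1/h,s\le\poly(L/\eps)$ for which Algorithm~\ref{alg:center} returns $\hat z\in\mathcal Z$ with $\E\|\hat z-z_S\|_1\le\delta m$. Its work is $m\poly(L/\eps)$ and its depth is $\poly(L/\eps)$.
\end{theorem}

\begin{theorem}\label{thm:pack}
Suppose that Algorithm~\ref{alg:main} ends with the second outcome of Theorem~\ref{thm:cover}. Then, with probability at least $1-2^{-L}$, we can find a feasible packing solution of value at least $m$, in $\tO(m^2)+m\poly(L/\eps)$ work and $\poly(L/\eps)$ depth.
\end{theorem}

\noindent\textbf{Remark.}
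These three theorems give Theorem~\ref{thm:main}. Algorithm~\ref{alg:main} has $O(mL/q)=\sqrt m\poly(L/\eps)$ rounds. Outside the oracle, each round takes $O(qm)$ work and $O(L)$ depth. There are $\poly(L/\eps)$ calls to \textsc{Center}. So the decision problem is solved within the claimed bounds, using $O(mL)$ oracle calls.

To optimize, first query $\one$, obtain a column $a$, and put $\tau_0=1/\|a\|_1$. Taking $\tau_0$ units of $a$ is a feasible packing, and $2\tau_0\one$ is a feasible cover. For a guess $\tau\in[\tau_0,2m\tau_0]$, multiply all columns by $\tau/m$ and solve the decision problem. This yields a packing of value at least $(1-\eps)\tau$ or a cover of cost at most $(1+15\eps)\tau$. Binary search over the guesses $\tau_0(1+\eps)^k$ takes $O(L)$ steps. It ends with a packing and a cover whose values are within a factor $1+O(\eps)$, and weak duality finishes the proof.

\subsection{Discussion of Main Technical Ideas Underlying Our Proofs}

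The analysis follows the exact center $z_S$ after every appended column, although the algorithm never computes it. Three design choices make this possible.

First, $y$ never decreases within an epoch, even when the center is recomputed. So a single bounded monotone function of $y$ pays for the concentrated rounds of all the batches in the epoch. An epoch contains many batches, which makes the oracle's answers much more spread out than the drift of the center within one batch. Raising prices is affordable because an epoch is short compared with $m$.

Second, large and small entries of a column are handled differently. Large entries avoid the drifting coordinates because of the random perturbation. Small entries contribute little in total, because the multiplicative update bounds the load on each resource.

Third, the term $R$ keeps the center stable, while the term $\phi$ keeps the underlying distribution concentrated. Together they handle price vectors whose coordinates range from $\eps$ to $m$.

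\section{Analysis of Algorithm for Covering LPs: Proof of Theorem~\ref{thm:cover}}

\subsection{Preliminaries and the Potential}

An integrable log-concave function decays exponentially, so the set $\{\Lambda_S<\infty\}$ is open. By the theory of regular exponential families~\cite{BN78}, $\nabla\Lambda_S$ maps this set bijectively onto $\R^m$, and $H_S$ is finite and differentiable with $\nabla H_S=(\nabla\Lambda_S)^{-1}$. Let $c_S=\nabla H_S(z_S)$, and let $\pi_S$ be the distribution with density proportional to $e^{\ip{c_S,y}-U_S(y)}$. Then $\pi_S$ has mean $z_S$, and $H_S(z_S)=\ip{c_S,z_S}-\Lambda_S(c_S)$. Since $R$ has infinite slope at the boundary, $z_S>0$, and so
\begin{equation}\label{eq:opt}
c_S+\nabla R(z_S)\ \text{ is a multiple of }\one .
\end{equation}
For $z,z'\in\mathcal Z$ let $\KL(z,z')=\sum_iz_i\log(z_i/z'_i)$. It is at least $\|\sqrt z-\sqrt{z'}\|_2^2$ and at least $\|z-z'\|_1^2/(2\bar m)$. We also use Gr\"unbaum's inequality in the form of~\cite{LV07}: a log-concave distribution gives mass at least $1/e$ to every closed half-space that contains its mean.

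\begin{lemma}\label{lem:progress}
If the list $S'$ extends $S$, then $\Psi(S')\ge\Psi(S)+\|\sqrt{z_{S'}}-\sqrt{z_S}\|_2^2$. If $S'$ adds one column $a$ with $\ip{a,z_S}\le1-\eps$, then $\Psi(S')\ge\Psi(S)+1/12$.
\end{lemma}
\begin{proof}
By~\eqref{eq:opt}, every $z\in\mathcal Z$ satisfies
$\ip{c_S,z}+R(z)=\ip{c_S,z_S}+R(z_S)+\KL(z,z_S)$.
Apply this at $z=z_{S'}$ and use $H_{S'}(z)\ge\ip{c_S,z}-\Lambda_{S'}(c_S)$. We get
\[
\Psi(S')-\Psi(S)\ge\KL(z_{S'},z_S)-\log\E_{Y\sim\pi_S}e^{U_S(Y)-U_{S'}(Y)}.
\]
Since $U_{S'}\ge U_S$, the first claim follows. For the second, $\ip{a,Y}\le1-\eps$ with probability at least $1/e$, and then $\ell(\ip{a,Y})\ge2^{1/3}-1$. So the expectation is at most $1-(1-e^{1-2^{1/3}})/e\le1-1/12$.
\end{proof}

\begin{lemma}\label{lem:range}
If $\Psi(S)\ge\Psi(\emptyset)+3mL$, then $\Gamma_S(y)\ge\eps m$ for every $y\ge0$ with $\one^Ty=m$.
\end{lemma}
\begin{proof}
We have $\phi\ge0$ and $\phi'(1)\ge1/3$, so $\int e^{-\phi}\le8$. Also $R\ge0$ on $\mathcal Z$. Hence $\Psi(\emptyset)\ge-\Lambda_\emptyset(0)\ge-3m$.

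Let $Y$ be uniform on $y+[0,2\eps]^m$. Its mean $z=y+\eps\one$ lies in $\mathcal Z$. Jensen's inequality gives $\Lambda_S(c)\ge m\log(2\eps)+\ip{c,z}-\E U_S(Y)$ for every $c$. Therefore
\[
\Psi(S)\le H_S(z)+R(z)\le m\log\tfrac1{2\eps}+L\bar m+\Gamma_S(y)/\eps+\bar m\log\bar m\le2mL+\Gamma_S(y)/\eps .
\]
It follows that $\Gamma_S(y)/\eps\ge mL-3m\ge m$.
\end{proof}

Write $S_0\preceq S$ when $S$ extends $S_0$. We measure the drift of the center between the two lists by the vector
\[
\Delta(S_0,S)=\frac2\eps\max_{S_0\preceq S'\preceq S}\bigl(\sqrt{z_{S'}}-\sqrt{z_{S_0}}\bigr)^2 .
\]

\begin{lemma}\label{lem:drift}
Suppose that $S$ extends $S_0$ by at most $m$ columns. Then
\[
z_{S'}\le(1+\eps)z_{S_0}+\Delta(S_0,S)\quad\text{for all }S_0\preceq S'\preceq S,
\]
and $\|\Delta(S_0,S)\|_1\le\frac{2L^2}{\eps}(\Psi(S)-\Psi(S_0))$.
\end{lemma}
\begin{proof}
The first claim follows from $(u+w)^2\le(1+\eps)u^2+(1+1/\eps)w^2$. The second is the Rademacher--Menshov argument. Index the intermediate lists by $t=0,1,\dots$. Each interval $[0,t]$ splits into dyadic intervals of distinct lengths, and there are at most $L$ lengths. By Cauchy--Schwarz, coordinate $i$ of the maximum is at most $L$ times the sum, over all dyadic intervals, of the squared increment of $\sqrt{z_i}$. Now sum over $i$. By Lemma~\ref{lem:progress}, the intervals of any one length contribute at most $\Psi(S)-\Psi(S_0)$ to that sum.
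\end{proof}

\subsection{Random Pricing Step}

For $v\in\R^m$, let $g(v)$ be the oracle's answer $a$ if $v\ge\eps\one$ and $\ip{a,v}<1$. Otherwise let $g(v)=0$. Then $\|g(v)\|_1\le1/\eps$. In every round in which the algorithm does not halt, $a_j=g(v_j)$ for all $j$. Define
\[
f(v)=\min\bigl(\{1\}\cup\{\ip{a,v}:a\text{ a column with }\|a\|_1\le1/\eps\}\bigr),\qquad F(y)=\E f(y+\xi),
\]
where $\xi$ has the distribution used in Algorithm~\ref{alg:main}. Both functions are concave and nondecreasing. For $y\ge2\eps\one$ we have $-1\le F(y)\le1$, because $\E\max_i(-y_i-\xi_i)_+\le m\sigma e^{-2L}\le\eps$. Moreover,
\begin{equation}\label{eq:super}
f(v)-f(v-w)\ge\ip{g(v),w}-\eps/m\qquad\text{for all }v\text{ and all }w\ge0 .
\end{equation}
If $g(v)=0$, this is monotonicity. If $g(v)=a\ne0$, it follows from $f(v-w)\le\ip{a,v-w}$ and $f(v)\ge\ip{a,v}-\eps/m$.

The next lemma says that a round raises $F$ unless the oracle's answer is well spread.

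\begin{lemma}\label{lem:gain}
Let $y\ge2\eps\one$, $\ \mu=\E g(y+\xi)$ and $y^+=y+\eps^2\sum_{j\le q}g(y+\xi_j)$. Then
\[
\E F(y^+)-F(y)\ge\kappa\min\{q\|\mu\|_2^2,\ \|\mu\|_2\}-1/m .
\]
\end{lemma}
\begin{proof}
Assume $\mu\ne0$ and put $q'=\min\{q/10,\ 1/(4\sqrt L\|\mu\|_2)\}$. We first replace the update by one with independent coordinates.

Extend $\xi_1,\xi_2,\dots$ to an infinite i.i.d.\ sequence. Let each index $j$ choose coordinate $i$ with probability $\eps g(y+\xi_j)_i$, and choose nothing with the remaining probability. Let $P$ be the vector that counts the choices of the first $q$ indices. Then $\E[y+\sigma P\mid\xi_1,\dots,\xi_q]\le y^+$, so $\E F(y^+)\ge\E F(y+\sigma P)$ by concavity and monotonicity.

Let $\nu$ be an independent Poisson variable with mean $q'$. Let $Q_i\in\{0,1\}$ indicate that some $j\le\nu$ chose $i$. The $Q_i$ are independent, with means $p_i=1-e^{-q'\eps\mu_i}$. These satisfy
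\[
p\ge q'\eps\mu/2,\qquad\|p\|_2\le1/(4\sqrt L).
\]
We have $Q\le P$ unless $\nu>q$, which has probability at most $e^{-q}$. Using~\eqref{eq:super} with a fresh $\xi$,
\begin{equation}\label{eq:gain1}
\E F(y^+)-F(y)\ge\sigma\sum_ip_i\,\E\bigl[g(y+\sigma Q+\xi)_i\mid Q_i=1\bigr]-\eps/m-2e^{-q}.
\end{equation}

Next we show that the shift $\sigma Q$ changes the distribution of the query only mildly. The density of $\xi_l+\sigma$ relative to that of $\xi_l$ is a function $\rho$ with values in $[1/e,e]$ and $\E\rho(\xi_l)=1$. Given $Q_i=1$, the density of $\sigma Q+\xi$ relative to that of $\xi$, at a point $u$, is
\[
\rho(u_i)\prod_{l\ne i}\bigl(1+p_l(\rho(u_l)-1)\bigr)\ \ge\ \exp\Bigl(-2+\sum_lp_l(\rho(u_l)-1)-3\|p\|_2^2\Bigr).
\]
Here we used $\log(1+x)\ge x-x^2$ for $|x|\le1/2$. When $u$ is distributed as $\xi$, Hoeffding's inequality shows that $\sum_lp_l(\rho(u_l)-1)\ge-1$ except with probability $e^{-5L}$. Outside this one event, the relative density is at least $e^{-4}$ for every $i$. Since $\|g\|_1\le1/\eps$, the first term on the right of~\eqref{eq:gain1} is at least
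\[
\sigma e^{-4}\ip{p,\mu}-e^{-5L}\ \ge\ \frac{\sigma\eps}{2e^4}\,q'\|\mu\|_2^2-e^{-5L}.
\]
Finally, $q'\|\mu\|_2^2\ge\min\{q\|\mu\|_2^2,\|\mu\|_2\}/L$ and $\sigma\eps/(2e^4L)\ge\kappa$. As $q\ge L$, the error terms total at most $1/m$.
\end{proof}

The update in Line~\ref{line:update} is at least as large as $y^+$, because $y\ge\eps\one$ and
\begin{equation}\label{eq:dominate}
\min\{\beta a,\one\}\ge\eps a\qquad\text{whenever }a\le\one/\eps .
\end{equation}
Fix an epoch, and let $\mu_r$ be the vector $\mu$ of its $r$th round. The epoch has at most $m$ rounds, and the gains $F(y^+)-F(y)$ of its rounds sum to at most $2$. This includes a last round in which the algorithm halts. So, conditioned on the history before the epoch,
\begin{equation}\label{eq:spread}
\E\sum_r\min\{q\|\mu_r\|_2^2,\ \|\mu_r\|_2\}\le3/\kappa .
\end{equation}

\begin{lemma}\label{lem:load}
The columns appended during one epoch satisfy $\sum_a\min\{\beta a,\one\}\le L^2\one$.
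\end{lemma}
\begin{proof}
The price $y_i$ starts at $2\eps$. By Line~\ref{line:budget}, it is at most $2m(1+q)$ after any execution of Line~\ref{line:update}. That line multiplies it by $1+\lambda_i\ge2^{\min\{\lambda_i,1\}}$. So the values $\min\{\lambda_i,1\}$ sum to at most $\log_2(2m^2/\eps)\le L$ over the epoch. In a kept round, $\lambda_i\le L\min\{\lambda_i,1\}$.
\end{proof}

\subsection{Coupling of Random Pricing and Centering}

\begin{lemma}\label{lem:epoch}
Condition on the history before an epoch. With probability at least $3/4$, either the algorithm halts during the epoch or $\Psi(S)$ grows by at least $N/20$.
\end{lemma}
\begin{proof}
Consider the $j$th call of a round. Let $S_0$ be the list at the start of the current batch, and let $\hat z$ be the center computed for it. Let $S^-$ be the current list followed by $g(v_1),\dots,g(v_{j-1})$. Define
\[
u=2|\hat z-z_{S_0}|+\Delta(S_0,S^-).
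\]
This vector is determined before $\xi_j$ is revealed. By Lemma~\ref{lem:drift},
\begin{equation}\label{eq:zu}
z_{S^-}\le(1+\eps)\hat z+u .
\end{equation}
Call a round \emph{concentrated} if $\|\mu_r\|_2>1/(\beta q)$. Say that a call \emph{collides} if its round is not concentrated, $\|u\|_1\le4L^2b/\eps$, and some coordinate $i$ has both $u_i>\eps^2$ and $g(v_j)_i>1/\beta$.

\smallskip\noindent\emph{Step 1: three likely events.} We claim that the following hold together with probability at least $3/4$.
\begin{enumerate}
\item[(a)] The errors $\|\hat z-z_{S_0}\|_1$ of the batches in the epoch sum to at most $b$.
\item[(b)] Every completed round that is not concentrated is kept.
\item[(c)] At most $N/5$ calls collide or lie in concentrated rounds.
\end{enumerate}
The sum in (a) has expectation at most $(N/b)\delta m=b/10$. So (a) fails with probability at most $1/10$.

In a round that is not concentrated, $\sum_j\min\{\beta g(v_j)_i,1\}$ is a sum of independent $[0,1]$ variables with mean at most $1$. It exceeds $L$ with probability at most $e^{e-1-L}$. A union bound over coordinates and rounds shows that (b) fails with probability at most $1/20$.

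Each concentrated round contributes at least $1/(\beta^2q)$ to the sum in~\eqref{eq:spread}. By~\eqref{eq:params}, the expected number of calls in such rounds is at most $3\beta^2q^2/\kappa\le N/100$. Each other round contributes $q\|\mu_r\|_2^2$. If $\|u\|_1\le4L^2b/\eps$, the set $J=\{i:u_i>\eps^2\}$ has at most $4L^2b/\eps^3$ elements. By Markov's inequality, the call then collides with conditional probability at most
\[
\beta\sum_{i\in J}\mu_{r,i}\le\beta\sqrt{4L^2b/\eps^3}\,\|\mu_r\|_2 .
\]
By Cauchy--Schwarz, \eqref{eq:spread} and~\eqref{eq:params}, the expected number of collisions is at most
$\beta\sqrt{4L^2b/\eps^3}\sqrt{3N/\kappa}\le N/100$.
So (c) fails with probability at most $1/10$.

From now on assume (a)--(c), and assume that the algorithm does not halt during the epoch. We may also assume that $\Psi$ grows by less than $N$.

\smallskip\noindent\emph{Step 2: the epoch does not end early.} Apply Lemma~\ref{lem:drift} from the start of the epoch. Together with (a), it shows that the coordinatewise maximum of the computed centers has $\ell_1$ norm at most
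\[
(1+\eps)\bar m+2L^2N/\eps+b\le\bigl((1+\eps)^2+\eps\bigr)m .
\]
Since $y\le2v_j$, each execution of Line~\ref{line:update} adds at most $\beta\sum_j\ip{a_j,y}\le2\beta q$ to $\one^Ty$. These additions total at most $2\beta N\le\eps m$. Hence
\[
\one^Ty\le2\eps m+(1+5\eps)\bigl((1+\eps)^2+\eps\bigr)m+\eps m\le(1+12\eps)m
\]
throughout, and the test in Line~\ref{line:budget} never fires.

\smallskip\noindent\emph{Step 3: each batch makes progress.} Fix a batch, and let $k$ be the number of its calls that are counted in (c). We show that $\Psi$ grows by at least $(9b/10-k)/12$ during the batch. This is clear if it grows by more than $b$, so assume that it does not.

For an appended column, $S^-$ is the actual list that precedes it. By (a) and Lemma~\ref{lem:drift}, its vector $u$ has $\|u\|_1\le2b+2L^2b/\eps\le4L^2b/\eps$. These vectors are nondecreasing along the batch. Bounding each by the last one and using Lemma~\ref{lem:load}, we get
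\[
\sum_{a\text{ appended in the batch}}\ip{\min\{a,\one/\beta\},u}\le\frac{L^2}\beta\cdot\frac{4L^2b}\eps=\frac{\eps b}{10}.
\]
So at most $b/10$ terms of this sum exceed $\eps$. By (b), at least $9b/10-k$ columns $a$ are appended, do not collide, and have a term of at most $\eps$.

Take such a column. The coordinates with $a_i\le1/\beta$ contribute at most $\eps$ to $\ip{a,u}$. The other coordinates have $u_i\le\eps^2$, so they contribute at most $\eps^2\|a\|_1\le\eps$. The query $v$ that produced $a$ satisfies $v\ge(1+5\eps)\hat z$ and $\ip{a,v}<1$. By~\eqref{eq:zu},
\[
\ip{a,z_{S^-}}\le\frac{1+\eps}{1+5\eps}+2\eps\le1-\eps .
\]
By Lemma~\ref{lem:progress}, this column raises $\Psi$ by at least $1/12$, and no column lowers $\Psi$. This proves the claim for the batch. Summing over the batches and using (c), the epoch raises $\Psi$ by at least $(9N/10-N/5)/12\ge N/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
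There are at most $EN\le201mL$ calls. By Lemma~\ref{lem:load} and~\eqref{eq:dominate}, every row sum is at most $EL^2/\eps=\Xi$. Line~\ref{line:fail} fires with probability at most $201m^2L\,e^{-L}\le(\eps/m)^7$.

Suppose that a vector is returned. It is feasible by the oracle's guarantee, and it costs at most $(1+\eps/m)(1+13\eps)m\le(1+15\eps)m$.

By Lemma~\ref{lem:epoch} and the Azuma--Hoeffding inequality, the following holds except with probability $e^{-L}$: either the algorithm halts before finishing its epochs, or at least $0.3E$ epochs each raise $\Psi$ by $N/20$. In the second case $\Psi(S)\ge\Psi(\emptyset)+3mL$, and Lemma~\ref{lem:range} applies.
\end{proof}

\section{Analysis of Centering and of the Packing LP Solver: Proofs of Theorems~\ref{thm:center} and~\ref{thm:pack}}\label{sec:routines}

\subsection{Centering}

Fix $S$ and write $U,c,\pi,z^*$ for $U_S,c_S,\pi_S,z_S$. Put $G=L+\Xi/\eps$. Then $\|\nabla U\|_\infty\le G$ and $\|d_j\|_\infty\le G$. Integration by parts gives $\E_\pi\nabla U=c$, so $\|c\|_\infty\le G$ as well.

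\begin{lemma}\label{lem:var}
$\E_{Y\sim\pi}\|Y-z^*\|_2^2\le13m$.
\end{lemma}
\begin{proof}
The Brascamp--Lieb inequality~\cite{BL76} states that if $Y$ has density proportional to $e^{-W}$, with $W\in C^2$ and $\nabla^2W\succ0$, then $\Var Y_i\le\E[(\nabla^2W(Y)^{-1})_{ii}]$. Let $s_i^2=\Var Y_i$. Since $\nabla^2U(y)\succeq\mathrm{diag}(\phi''(y))$,
\[
s_i^2\le\E(1+|Y_i|)^{1+1/L}\le(1+z_i^*+s_i)^{1+1/L}.
\]
If $s_i\ge1+z_i^*$, then $s_i^2\le(2s_i)^{1.1}$, which gives $s_i^2\le6$. Otherwise $s_i^2\le(2+2z^*_i)^{1+1/L}\le2e(1+z_i^*)$. In both cases $s_i^2\le6(1+z_i^*)$, and we sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
For the analysis, let $Y_1^*,\dots,Y_M^*$ be independent stationary solutions of
\[
dY_j^*=(c-\nabla U(Y_j^*))\,dt+\sqrt2\,dB_j .
\]
The drift is Lipschitz, and $Y_j^*(t)\sim\pi$ for all $t$. Each step of Algorithm~\ref{alg:center} corresponds to a time interval of length $h$, and we let $\sqrt h\,\zeta_j$ be the increment of $B_j$ over that interval.

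Consider one step, shifted to the interval $[0,h]$. Write $Y_j^*=Y_j^*(0)$, and let $d_j^*$ be the average of $\nabla U(Y_j^*(t))$ over the interval. A superscript $+$ marks values after the step.

\smallskip\noindent\emph{The deviations.} Put $D_j=X_j-(Y_j^*-\bar Y^*)$. Then $\bar D=0$, and the noise cancels in the update:
$D_j^+=D_j-h(d_j-d_j^*)+h(\bar d-\bar d^*)$. Therefore
\begin{equation}\label{eq:dev}
\tfrac12\avg_j\|D_j^+\|_2^2\le\tfrac12\avg_j\|D_j\|_2^2-h\avg_j\ip{d_j-d_j^*,D_j}+2h^2G^2m .
\end{equation}

\noindent\emph{The mean.} The update of $z$ makes $h\bar d+(1+h)\nabla R(z^+)-\nabla R(z)$ a multiple of $\one$. Pair this vector with $z^+-z^*$ and use~\eqref{eq:opt} and the three-point identity for $\KL$. This gives
\[
h\ip{\bar d-c+\nabla R(z^+)-\nabla R(z^*),\,z^+-z^*}=\KL(z^*,z)-\KL(z^*,z^+)-\KL(z^+,z).
\]
By Pinsker's inequality,
\begin{gather*}
\ip{\nabla R(z^+)-\nabla R(z^*),z^+-z^*}\ge\|z^+-z^*\|_1^2/\bar m,\\
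h\ip{\bar d-c,z-z^+}-\KL(z^+,z)\le2h^2G^2\bar m .
\end{gather*}
Hence
\begin{equation}\label{eq:mean}
\KL(z^*,z^+)+\frac h{\bar m}\|z^+-z^*\|_1^2\le\KL(z^*,z)-h\ip{\bar d-c,z-z^*}+2h^2G^2\bar m .
\end{equation}

\noindent\emph{The first-order terms.} Since $D_j=(Y_j-Y_j^*)-(z-\bar Y^*)$, the inner products in~\eqref{eq:dev} and~\eqref{eq:mean} add up to
\[
\avg_j\ip{d_j-d_j^*,Y_j-Y_j^*}+\ip{\bar d^*-c,z-z^*}+\ip{\bar d-\bar d^*,\bar Y^*-z^*}.
\]
We bound the expectation of each term from below. The $d_j^*$ are i.i.d.\ with mean $c$ and entries in $[-G,G]$. So $\E\|\bar d^*-c\|_\infty\le G\sqrt{L/M}$, and the second term has expectation at least $-2\bar mG\sqrt{L/M}$. By Lemma~\ref{lem:var}, the third has expectation at least $-2Gm\sqrt{13/M}$.

In the first term, $\hat p_j$ is unbiased, so we may replace $d_j$ by $\tilde d_j=\phi'(Y_j)+A_S\ell'(\hat r_j)$. The functions $\phi'$ and $\ell'$ are nondecreasing, and $\ell'$ takes values in an interval of length $1/\eps$. Thus for every $Y'\in\R^m$,
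\[
\ip{\tilde d_j-\nabla U(Y'),Y_j-Y'}\ge-\|\hat r_j-A_S^TY_j\|_1/\eps .
\]
Take $Y'=Y_j^*(t)$, replace $Y_j^*(t)$ by $Y_j^*$ in the second argument, and average over $t\in[0,h]$. The replacement costs at most $2G\|Y_j^*(t)-Y_j^*\|_1$, whose expectation is at most $2Gm(2Gh+\sqrt{2h})$. From the update rule for $X_j$, we have $\E\|Y_j\|_1=O(m(1+GhK))$ at every step. By Lemma~\ref{lem:sample}, the first term therefore has expectation at least
\[
-m\cdot O\bigl(G^2h+G\sqrt h+G(1+GhK)/\sqrt s\bigr).
\]

\noindent\emph{Summation.} At the start, $\E[\KL(z^*,z)+\frac12\avg_j\|D_j\|_2^2]\le\bar m\log m+7m\le mL$, by Lemma~\ref{lem:var}. Add~\eqref{eq:dev} and~\eqref{eq:mean}, sum over the $K$ steps, and use convexity of the squared norm. We obtain
\[
\frac{\E\|\hat z-z^*\|_1^2}{m^2}=O\Bigl(\frac L{hK}+G^2h+G\sqrt h+G\sqrt{\frac LM}+\frac{G(1+GhK)}{\sqrt s}\Bigr).
\]
Choose the product $hK$ first, and then $h$, $M$ and $s$, so that the right side is at most $\delta^2$. All of $K,M,1/h,s$ are then polynomial in $G$, $L$ and $1/\delta$. The work and depth follow from Lemma~\ref{lem:sample}.
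\end{proof}

\subsection{Recovering a Packing Solution}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
Let $K=s=\lceil64L\Xi^2/\eps^2\rceil$ and $y_1=\one$. For $k=1,\dots,K$, do the following with the estimates of Lemma~\ref{lem:sample}.
\begin{itemize}
\item Estimate $A_S^Ty_k$ by $\hat r_k$, and let $w_k\in\{0,1\}^{|S|}$ indicate the entries of $\hat r_k$ below $1$.
\item Estimate $A_Sw_k$ by $\hat p_k$.
\item Let $y_{k+1}$ be proportional to $y_k\circ\exp\bigl(\sqrt{8\log m/K}\;\hat p_k/\Xi\bigr)$, with $\one^Ty_{k+1}=m$.
\end{itemize}
Let $w=\avg_kw_k$. The regret bound for exponential weights gives
\[
m\|\avg_k\hat p_k\|_\infty\le\avg_k\ip{\hat p_k,y_k}+m\Xi\sqrt{L/K}.
\]
If $w_k$ misclassifies a column $a$, then $|1-\ip{a,y_k}|$ is at most the estimation error on $a$. Therefore
\[
\ip{w_k,\one-A_S^Ty_k}\ge\Gamma_S(y_k)-\|\hat r_k-A_S^Ty_k\|_1\ge\eps m-\|\hat r_k-A_S^Ty_k\|_1 .
\]
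Together these give $\one^Tw-m\|A_Sw\|_\infty\ge\eps m-\mathcal E$, where
\[
\mathcal E=\avg_k\|\hat r_k-A_S^Ty_k\|_1+2m\avg_k\|\hat p_k-A_Sw_k\|_\infty+m\Xi\sqrt{L/K}.
\]
By Lemma~\ref{lem:sample}, $\E\mathcal E\le\eps m/2$. So with probability at least $1/2$ we have $\one^Tw>m\|A_Sw\|_\infty$. In that case $w/\|A_Sw\|_\infty$ is a feasible packing of value more than $m$. This condition can be checked exactly in $O(m|S|)=\tO(m^2)$ work. We run $L$ independent trials.
\end{proof}

\section{Lower Bound on the Number of Rounds: Proof of Theorem~\ref{thm:lower}}

Put $s=\lceil\log_2(10Q+10)\rceil$. Let $G_1,\dots,G_{r+1}$ be independent lists, each consisting of $s$ independent uniform elements of $\{1,\dots,m\}$. The columns of \emph{level} $j$ are
\[
e_i+\frac{2j}{m}\one\qquad(i\in G_j).
\]
The oracle breaks ties by lowest level and then by position in the list. The indicator vector of $\bigcup_jG_j$ is a feasible cover, so $\opt\le(r+1)s$.

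For $y\ge0$ let $\bar y=\one^Ty/m$. Say that level $j$ \emph{blocks} $y$ if $y_i\le2\bar y$ for some $i\in G_j$. At least half of the coordinates of $y$ satisfy this inequality. So a vector that is independent of $G_j$ is blocked by level $j$ with probability at least $1-2^{-s}$. If level $j$ blocks $y$, then it contains a column of price at most $(2j+2)\bar y$, while every column of a higher level has price at least $(2j+2)\bar y$. The oracle's answer then depends only on $G_1,\dots,G_j$.

Fix the algorithm's coins, and simulate it while answering round $j$ using levels $1,\dots,j$ only. In this simulation the queries of round $j$ are independent of $G_j$, and the output is independent of $G_{r+1}$. With probability at least $1-(Q+1)2^{-s}\ge9/10$, every query is blocked by the level of its round, and the output $y$ is blocked by level $r+1$. On this event the simulation agrees with the true run. If $y$ is feasible, then $(2r+4)\bar y\ge1$, so $y$ costs at least $m/(2r+4)$.

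With positive probability this event occurs and the algorithm succeeds. Hence $m/(2r+4)\le\alpha(r+1)s$, which gives $(r+2)^2\ge m/(2\alpha s)$.\qed

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $T=|S|$, and let $\rho_i\le\Xi$ be the sum of row $i$. Binary search in the prefix sums draws a column index $t$ with probability $(A_S)_{it}/\rho_i$.

For the first part, put $Z=\sum_i|v_i|\rho_i\le\Xi\|v\|_1$, and assume $Z>0$, since otherwise $\hat r=0$ is exact. Draw $sT$ independent pairs $(i,t)$, each with probability $|v_i|(A_S)_{it}/Z$. For each pair, add $\mathrm{sign}(v_i)Z/(sT)$ to $\hat r_t$. Then $\hat r_t$ is unbiased and has variance at most $Z(A_S^T|v|)_t/(sT)$. Since $\sum_t(A_S^T|v|)_t=Z$, Cauchy--Schwarz bounds the expected $\ell_1$ error by $Z/\sqrt s$.

For the second part, draw $s$ indices $t$ from each nonzero row $i$, and let $\hat p_i$ be $\rho_i$ times the average of the values $w_t$. The error bound is the standard maximal inequality for $m$ averages of bounded variables.
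\end{proof}

\paragraph{The decision problem when $m<(L/\eps)^{C_0}$.}
In this range every polynomial in $m$ is $\poly(L/\eps)$, so only the number of calls needs care. We use Vaidya's deterministic cutting plane method~\cite{Vai96}, started from the box $[0,2m]^m$. Within $O(mL)$ separation queries and $\poly(m,L)$ operations, it either finds a point that the separation routine accepts, or it collects half-spaces that cut the box down to volume less than $\eps^m$.

To answer a query $y$, first test the constraints $y\ge0$ and $\one^Ty\le\bar m$. If they hold, call the pricing oracle and obtain $a$. Accept if $\ip{a,y}\ge1$, and otherwise return the half-space $\ip{a,\cdot}\ge1$. An accepted point, multiplied by $1+\eps/m$, is a feasible cover of cost at most $(1+15\eps)m$.

Suppose that no point is accepted. If some $y^*\ge0$ of cost at most $m$ covered all the collected columns, then the cube $y^*+[0,\eps]^m$ would have survived, which is impossible. So the explicit LP on the collected columns has value more than $m$. The deterministic solver of~\cite{AO15} then finds a packing of value at least $(1-\eps)m$ in $\poly(m/\eps)$ operations.

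\end{document}
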